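\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ot}{\otimes}
\newcommand{\vNT}{\overline{\otimes}}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}

\begin{document}

\title{Sharp Boyd interpolation for noncommutative maximal operators}
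\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal form of Boyd's interpolation theorem for noncommutative maximal operators. For positive families of weak types $(p,p)$ and $(q,q)$, $0<p<q\leq\infty$, a two-weight condition of Muckenhoupt type characterizes the functions which bound the singular values of a majorant. This identifies all pairs of symmetric quasi-Banach spaces for which interpolation is possible, and it gives the exact order of the constant in the noncommutative Marcinkiewicz theorem. The same condition is necessary and sufficient in Doob's maximal inequality. We deduce that martingales with $m$ parameters satisfy a weak type $L\log^{2m-2}L$ inequality, and we show that they can diverge in every larger Orlicz class. For $m=2$ this confirms a conjecture of Conde-Alonso, Gonz\'alez-P\'erez and Parcet.
\end{abstract}

\maketitle

\section{Introduction}

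Two weak type estimates for an operator imply norm estimates on a wide range of symmetric function spaces. This principle goes back to Marcinkiewicz \cite{Mar39} and reached its final form in the work of Calder\'on \cite{Cal66} and Boyd \cite{Boy69}. Their theory is complete because the whole content of the two estimates is expressed by a single inequality between decreasing rearrangements. In the version found by Dirksen \cite{Dir}, a subconvex operator $T$ on functions has Marcinkiewicz weak types $(p,p)$ and $(q,q)$ exactly when
\begin{equation}\label{eqn:scalar}
\mu_t(Tf)\leq C\mu_t(\Theta_{p,q}f)\qquad (t>0),
\end{equation}
where
$$\Theta_{p,q}f=f\ot\theta_{p,q},\qquad \theta_{p,q}(s)=\min\{s^{-1/p},s^{-1/q}\}.$$
Boyd's theorem follows, since $\Theta_{p,q}$ is bounded on every symmetric space $E$ whose Boyd indices satisfy $p<p_E\leq q_E<q$. The main result of \cite{Dir}, Theorem 4.8, carries this over to a midpoint subconvex map between noncommutative spaces, provided that $E$ is $s$-convex for some $s>0$.

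Much less is known for noncommutative maximal operators. A family $(T_\al x)$ of positive operators has no supremum. Weak type estimates are formulated, following Cuculescu \cite{Cuc71}, by means of projections on which all $T_\al x$ are small. Norm estimates, in the sense of Pisier \cite{Pis98} and Junge \cite{Jun02}, require a \emph{majorant}, that is, one operator $a$ with $T_\al x\leq a$ for all $\al$. Junge and Xu \cite{JuX07} showed how to pass from the former to the latter in $L^r$, with a constant of order $(r-p)^{-2}$. Results for symmetric spaces were obtained in \cite{Dir}, Theorem 5.5, and in \cite{BCO}. Dirksen \cite{Dir15} then treated restricted weak types and fully symmetric Banach spaces. His majorant is submajorized by a Calder\'on operator with exponents strictly between $p$ and $q$, and he observed that the direct analogue of \eqref{eqn:scalar} is false. Cadilhac and Ricard \cite{CaR} gave a short proof which yields one majorant for all $L^r$ at the cost of a logarithm, and they showed that positivity cannot be dispensed with. For martingales, Jiao, Sukochev, Wu and Zanin \cite{JSWZ} proved a submajorization form of the dual Doob inequality. These results leave open what should replace \eqref{eqn:scalar}.

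In this paper we answer that question for all $0<p<q\leq\infty$. Let $f,g$ be decreasing functions and let
$$k_f(t)=\inf\{t^{-1/p}\|f_0\|_{L^p}+t^{-1/q}\|f_1\|_{L^q} : f=f_0+f_1\},$$
which is equivalent to $\mu_t(\Theta_{p,q}f)$. Our main result, Theorem~\ref{thm:main}, states that every subconvex family $(T_\al)$ of weak types $(p,p)$ and $(q,q)$ admits, whenever $\mu(x)\leq f$, a majorant of $(T_\al x)$ with $\mu(a)\leq Cg$ if and only if
\begin{equation}\label{eqn:cond}
[f,g]:=\sup_{t>0}\ k_f(t)\int_0^\infty\frac{|\theta_{p,q}'(s)|}{g(st)}\,ds<\infty .
\end{equation}
The best constant $C$ is comparable to $[f,g]$. The commutative criterion has $1/g(t)$ in place of the integral. Since the estimate for $\mu(a)$ is pointwise, it requires neither convexity nor full symmetry of the function spaces to which it is applied. We obtain a description of all pairs of symmetric quasi-Banach spaces for which interpolation is possible, and a maximal version of Boyd's theorem which contains the main theorem of \cite{Dir} up to the value of the constant. We also find that the best constant in the noncommutative Marcinkiewicz theorem has order
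$$\Big(\frac{r}{r-p}+\frac{q}{q-r}\Big)^{1+\frac1r}.$$
In particular, the exponent $2$ in \cite{CaR,Dir15,JuX07} is not optimal for Marcinkiewicz weak type $(p,p)$ when $p>1$.

For $p=1$ and $q=\infty$, condition \eqref{eqn:cond} reads
\begin{equation}\label{eqn:Muck}
[f,g]=\sup_{t>0}\ \int_0^t f(s)\,ds\int_t^\infty\frac{ds}{s^2g(s)}<\infty,
\end{equation}
and we show that it is already necessary for martingales. We then turn to martingales with several parameters. Conde-Alonso, Gonz\'alez-P\'erez and Parcet \cite{CGP} proved a weak type $L\log^{2+\eps}L$ inequality for two parameters and conjectured that $\eps$ can be removed. Gonz\'alez-P\'erez, Parcet and P\'erez Garc\'ia \cite{GPP} showed that the exponent $2$ cannot be lowered. In their Problem 1 they ask whether the conjectured inequality holds, and whether $L\log^2L$ is the largest Orlicz class in which there is bilateral almost uniform convergence. Theorems~\ref{thm:strong} and \ref{thm:Saks} answer both questions affirmatively.

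Building a majorant from a chain of projections by the Cauchy--Schwarz inequality is an idea of \cite{Dir15} and \cite{CaR}. In those papers $x$ is written as a series of projections, and one majorant is built for each term. We instead cut $x$ along a sparse sequence adapted to its $K$-functional, a familiar device in real interpolation \cite{BrK91,Jan81}, and use a single chain for all pieces. The pieces then turn out to be almost orthogonal. The lower bounds all come from one trace inequality, Lemma~\ref{lem:test}. Constants are determined only up to factors depending on $p$ and $q$, and we do not consider restricted weak type. The appendix treats other endpoint spaces, including the Lorentz spaces used by Calder\'on and Boyd.

\section{Symmetric spaces and maximal families}

We use the terminology of \cite{Dir}. Throughout, $\cM$ and $\cN$ are von Neumann algebras with normal, semi-finite, faithful traces $\tau$ and $\si$, and $S(\tau)$, $S(\si)$ are the algebras of measurable operators. We write $e^{|x|}$ for the spectral measure of $|x|$ and set
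$$d(v;x)=\tau(e^{|x|}(v,\infty)),\qquad \mu_t(x)=\inf\{v>0 : d(v;x)\leq t\}.$$
The same notation is used for functions. We take the basic properties of $\mu$ from \cite{FaK86}, in particular
$$\mu_t(x)=\inf\{\|xe\|_\infty : \tau(e^\perp)\leq t\},\qquad |\tau(xy)|\leq\int_0^\infty\mu_t(x)\mu_t(y)\,dt,$$
where $e$ runs over projections. Recall also that $S(\tau)_+$ is closed in measure. Monotonicity is meant in the wide sense, and a \emph{decreasing function} is a decreasing map from $(0,\infty)$ to $[0,\infty)$.

A \emph{symmetric space} is a nonzero symmetric quasi-Banach function space $E$ on $\R_+$, and $\|x\|_E=\|\mu(x)\|_E$. The dilations $D_af(s)=f(as)$ are bounded on $E$. The Boyd indices $p_E$ and $q_E$ are the limits of $\log s/\log\|D_{1/s}\|$ as $s\to\infty$ and as $s\to0$, respectively.

We fix $0<p<q\leq\infty$ and abbreviate $\theta=\theta_{p,q}$ and $\Theta=\Theta_{p,q}$. The following facts are in \cite{Dir}, Lemmas 3.1, 3.2 and Corollary 3.6.

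\begin{lemma}\label{lem:Theta}
For $f\geq0$ and $v>0$,
\begin{equation}\label{eqn:distTheta}
d(v;\Theta f)=\int_{\{f>v\}}(f/v)^p+\int_{\{f\leq v\}}(f/v)^q,
\end{equation}
where the last term is omitted if $q=\infty$. If $p<p_E$, and $q_E<q$ or $q=\infty$, then $\|\Theta f\|_E\lesssim_{p,q,E}\|f\|_E$.
\end{lemma}

\subsection{The $K$-functional}

The construction of majorants works for any two symmetric spaces $X_0,X_1$ in the role of $L^p,L^q$. For $f\in X_0+X_1$ put
$$k_f(t)=\inf\{t^{-1/p}\|f_0\|_{X_0}+t^{-1/q}\|f_1\|_{X_1} : f=f_0+f_1\}.$$
Clearly $t^{1/p}k_f(t)$ increases and $t^{1/q}k_f(t)$ decreases. Equivalently,
\begin{equation}\label{eqn:quasiconc}
k_f(st)\geq\theta(s)k_f(t)\qquad(s,t>0).
\end{equation}
Thus $k_f$ is continuous and decreasing. It is strictly positive if $f\neq0$, and it is monotone in $|f|$. Let $\cD$ be the cone of all $x\in S(\tau)_+$ with $\mu(x)\in X_0+X_1$, and write $k_x=k_{\mu(x)}$.

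\begin{lemma}\label{lem:kTheta}
If $X_0=L^p$ and $X_1=L^q$, then $2^{-1/p}\mu(\Theta f)\leq k_f\leq2\mu(\Theta f)$.
\end{lemma}
\begin{proof}
For $r=p,q$ we have $\theta(s)\leq s^{-1/r}$, and so $\mu_t(\Theta h)\leq t^{-1/r}\|h\|_{L^r}$. Hence $\mu_t(\Theta f)\leq k_f(t/2)\leq2^{1/p}k_f(t)$. Conversely, let $f\geq0$ and $v>\mu_t(\Theta f)$. Then \eqref{eqn:distTheta} gives $\|f\chi_{\{f>v\}}\|_{L^p}\leq vt^{1/p}$ and $\|f\chi_{\{f\leq v\}}\|_{L^q}\leq vt^{1/q}$.
\end{proof}

Set $C_0=8\max_{i=0,1}\|D_{1/2}\|_{X_i\to X_i}$. For $X_0=L^p$ and $X_1=L^q$ this depends only on $p$.

\begin{lemma}\label{lem:split}
For $x\in\cD$ and $t>0$ there is a spectral projection $P(t)$ of $x$ with
$$t^{-1/p}\|xP(t)\|_{X_0}+t^{-1/q}\|xP(t)^\perp\|_{X_1}\leq C_0k_x(t).$$
\end{lemma}
\begin{proof}
Let $x\neq0$ and choose $\mu(x)=f_0+f_1$ attaining $k_x(t)$ up to a factor $2$. Let $G$ be the set of $n\in\Z$ with $d(2^{n-1};f_0)\geq d(2^{n-1};f_1)$, and let $P=e^x(\bigcup_{n\in G}(2^n,2^{n+1}])$. If $d(v;xP)>0$, there is a least $n\in G$ with $2^{n+1}>v$, and
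$$d(v;xP)\leq d(2^n;x)\leq 2d(2^{n-1};f_0)\leq2d(v/4;f_0).$$
Hence $\mu(xP)\leq4D_{1/2}\mu(f_0)$. In the same way, $\mu(xP^\perp)\leq4D_{1/2}\mu(f_1)$.
\end{proof}

\subsection{Families of weak type}

For a family $y=(y_\al)$ in $S(\si)_+$ and a symmetric space $F$, define
\begin{align*}
\mu^+_t(y)&=\inf\Big\{\sup_\al\|ey_\al e\|_\infty : e\in\cN\text{ a projection},\ \si(e^\perp)\leq t\Big\},\\
\|y\|_{F(\cN;l^\infty)}&=\inf\{\|a\|_F : a\in S(\si)_+,\ y_\al\leq a\text{ for all }\al\}.
\end{align*}
The first quantity underlies the usual weak maximal quasi-norms, and the second is the maximal quasi-norm of \cite{Dir15}. Since $\|ey_\al e\|_\infty=\|y_\al^{1/2}e\|_\infty^2$, we have $\mu_t(y_\al)\leq\mu_t^+(y)$, with equality if the family has one member. Moreover, for any contraction $u\in\cN$,
\begin{equation}\label{eqn:muplus}
\mu^+_{s+t}(y+z)\leq\mu^+_s(y)+\mu^+_t(z),\qquad \mu^+_t(u^*yu)\leq\mu^+_t(y).
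\end{equation}
The first inequality follows by intersecting projections. For the second, given $e$, let $e'$ be the projection onto $\ker(e^\perp u)$. Then $\si(e'^\perp)\leq\si(e^\perp)$ and $ue'=eue'$.

\begin{definition}\label{def:subconv}
A family $T=(T_\al)$ of maps $T_\al:\cD\to S(\si)_+$ is \emph{subconvex} if for all $x,y\in\cD$ there are $c>0$ and contractions $u,w\in\cN$ such that
$$T_\al(x+y)\leq c^{-1}u^*T_\al(cx)u+c^{-1}w^*T_\al(cy)w\qquad\text{for all }\al.$$
It has \emph{weak types $(X_0,p)$ and $(X_1,q)$} with constant $C_T$ if
$$\mu_t^+(Tx)\leq C_T\min\{t^{-1/p}\|x\|_{X_0},\,t^{-1/q}\|x\|_{X_1}\}\qquad(x\in\cD,\ t>0).$$
For $X_0=L^p$ and $X_1=L^q$ we speak of \emph{Marcinkiewicz weak types $(p,p)$ and $(q,q)$}.
\end{definition}

The last notion is the weak type of \cite{CaR,JuX07}. Weak type $(\infty,\infty)$ just means that $\|T_\al x\|_\infty\leq C_T\|x\|_\infty$. Families of positive linear, subadditive or midpoint convex maps are subconvex. So is the single map $x\mapsto|Vx|$, if $V$ is midpoint subconvex in the sense of \cite{Dir}. We do not assume that $T_\al$ preserves order.

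Let us call any family $(c^{-1}u^*T_\al(cy)u)_\al$, with $c>0$ and $\|u\|_\infty\leq1$, a \emph{copy} of $Ty$. By \eqref{eqn:muplus}, it obeys the same weak type estimates as $Ty$. By subconvexity, each copy of $T(y+z)$ is dominated by the sum of a copy of $Ty$ and a copy of $Tz$. If $C_T=1$, then Lemma~\ref{lem:split} and \eqref{eqn:muplus} show that every copy $Z$ of $Ty$ satisfies
\begin{equation}\label{eqn:copy}
\mu_t^+(Z)\leq2^{1/p}C_0\,k_y(t)\qquad(t>0).
\end{equation}

\section{Construction of majorants}

For a decreasing function $g$ we set
$$Hg(t)=\int_0^\infty\frac{|\theta'(s)|}{g(st)}\,ds=\frac{t^{1/p}}{p}\int_t^\infty\frac{s^{-1/p}}{g(s)}\frac{ds}{s}+\frac{t^{1/q}}{q}\int_0^t\frac{s^{-1/q}}{g(s)}\frac{ds}{s}$$
and $[f,g]=\sup_{t>0}k_f(t)Hg(t)$. The last integral is omitted if $q=\infty$, and $1/0=\infty$. Note that $Hg$ is increasing and $Hg\geq1/g$. In particular, $[f,g]\leq1$ implies $k_f\leq g$.

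In this section $T$ is a subconvex family of weak types $(X_0,p)$ and $(X_1,q)$ with constant $1$, and $0\neq x\in\cD$ is fixed. Implied constants depend only on $p$ and $C_0$. Put
$$k=k_x,\qquad A(t)=t^{1/p}k(t),\qquad B(t)=t^{1/q}k(t).$$

We use two partitions of $(0,\infty)$. For the first, let $t_0=1$. For $j\geq0$, let $t_{j+1}$ be the smallest $t$ with $A(t)\geq2A(t_j)$ and $B(t)\leq B(t_j)/2$. For $j\leq0$, let $t_{j-1}$ be the largest $t$ with $A(t)\leq A(t_j)/2$ and $B(t)\geq2B(t_j)$. If no such $t$ exists, this term and all further terms are $\infty$, respectively $0$. Thus
\begin{equation}\label{eqn:sparse}
A(t_{j+1})\geq2A(t_j),\qquad B(t_{j+1})\leq\tfrac12B(t_j)\qquad(0<t_j<t_{j+1}<\infty).
\end{equation}
Since $A(t)/B(t)=t^{1/p-1/q}$, the intervals $J_j=[t_j,t_{j+1})\cap(0,\infty)$, some of which may be empty, partition $(0,\infty)$. By the extremal choice of the $t_j$ and the monotonicity and continuity of $A$ and $B$,
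\begin{equation}\label{eqn:dichotomy}
\text{one of $A$, $B$ varies by a factor at most $2$ on $\overline{J_j}\cap(0,\infty)$.}
\end{equation}

\begin{lemma}\label{lem:pieces}
There are families $Z_j=(Z_{j,\al})_\al$ in $S(\si)_+$, $j\in\Z$, such that
\begin{equation}\label{eqn:Zj}
\mu^+_{\delta s}(Z_j)\lesssim\delta^{-1/p}\,2^{-|i-j|}\,k(s)\qquad(s\in J_i,\ 0<\delta\leq1)
\end{equation}
and, for every $\al$,
\begin{equation}\label{eqn:sumZ}
T_\al x\leq\sum_{-N\leq j<N}Z_{j,\al}+W_{N,\al},
\end{equation}
where $W_{N,\al}\to0$ in measure as $N\to\infty$.
\end{lemma}
\begin{proof}
Take $P(t)$ from Lemma~\ref{lem:split} and put $P(0)=0$, $P(\infty)=1$. The commuting projections
$$P_j=\bigvee_{0\leq i\leq j}P(t_i)\quad(j\geq0),\qquad P_j=\bigwedge_{j\leq i\leq0}P(t_i)\quad(j\leq0)$$
increase, and $P_{j+1}-P_j\leq P(t_{j+1})P(t_j)^\perp$. Let $x_j=x(P_{j+1}-P_j)$, which vanishes if $J_j$ is empty. Suppose that $x_j\neq0$ and $s\in J_i$. By \eqref{eqn:sparse},
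\begin{align*}
k_{x_j}(s)&\leq s^{-1/p}\|x_j\|_{X_0}\leq C_0s^{-1/p}A(t_{j+1})\leq C_02^{1-(i-j)}k(s)&&(i>j),\\
k_{x_j}(s)&\leq s^{-1/q}\|x_j\|_{X_1}\leq C_0s^{-1/q}B(t_j)\leq C_02^{1-(j-i)}k(s)&&(i<j).
\end{align*}
For $i=j$ we use $k_{x_j}\leq k$. By \eqref{eqn:copy} and \eqref{eqn:quasiconc}, every copy of $Tx_j$ therefore satisfies \eqref{eqn:Zj}.

Now apply subconvexity to $x=xP_0+xP_0^\perp$, and then successively to
$$xP_{-N}=x_{-N-1}+xP_{-N-1},\qquad xP_N^\perp=x_N+xP_{N+1}^\perp\qquad(N\geq0).$$
This produces copies $Z_j$ of $Tx_j$, independent of $N$, for which \eqref{eqn:sumZ} holds with $W_N$ the sum of a copy of $T(xP_{-N})$ and a copy of $T(xP_N^\perp)$. Since
$$\|xP_{-N}\|_{X_0}\leq C_02^{-N}A(1),\qquad\|xP_N^\perp\|_{X_1}\leq C_02^{-N}B(1),$$
the weak type estimates show that $W_{N,\al}\to0$ in measure.
\end{proof}

The second partition consists of level sets of $k$. Let $s_n=\inf\{s>0 : k(s)\leq2^{-n}\}\in[0,\infty]$ and
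$$I_n=\{s>0 : 2^{-n-1}<k(s)\leq2^{-n}\}=[s_n,s_{n+1})\cap(0,\infty).$$
The set $\Lambda=\{n : I_n\neq\emptyset\}$ is an interval of integers. If $0<s_n<\infty$, then $k(s_n)=2^{-n}$. As $A$ increases, $s_{n+1}\geq2^ps_n$ for all $n$. By \eqref{eqn:sparse} we have $k(t_{j+1})\leq k(t_j)/2$, so $I_n$ contains at most one $t_j$ and meets at most two of the $J_i$. For $n\in\Lambda$, let $i(n)$ be the largest $i$ with $I_n\cap J_i\neq\emptyset$. Then $i(n)$ is increasing and $t_{i(n)}<s_{n+1}\leq t_{i(n)+1}$.

\begin{lemma}\label{lem:chain}
There is a decreasing sequence of projections $(e_n)_{n\in\Lambda}$ in $\cN$ such that $\si(e_n^\perp)\leq s_n$ and, for all $j$ and $\al$,
\begin{equation}\label{eqn:chain}
\|e_nZ_{j,\al}e_n\|_\infty\lesssim2^{-|j-i(n)|/2}\,2^{-n}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\eta^{-1}=\sum_{j\in\Z}2^{-p|j|/2}\sum_{l\geq0}2^{-pl}$. If $s_n>0$, apply \eqref{eqn:Zj} with $s=s_n$ and $\delta=\eta2^{-p|j-i(n)|/2}$. We obtain a projection $e_{j,n}$ which satisfies \eqref{eqn:chain} for this $j$ and all $\al$, and
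$$\si(e_{j,n}^\perp)\leq\eta2^{-p|j-i(n)|/2}s_n.$$
If $s_n=0$, then $e_{j,n}=1$ has the same properties, as is seen by letting $s\downarrow0$ in \eqref{eqn:Zj} with $\delta=1$. Let $e_n$ be the infimum of all $e_{j,l}$ with $j\in\Z$, $l\in\Lambda$ and $l\leq n$. Since $s_l\leq2^{-p(n-l)}s_n$, the choice of $\eta$ gives $\si(e_n^\perp)\leq s_n$.
\end{proof}

So far $g$ has played no role. It enters through the next estimate.

\begin{lemma}\label{lem:block}
Suppose that $[\mu(x),g]\leq1$ and let $c_n=\inf_{I_n}g$. Then
$$\sum_{n:\,i(n)=i}\frac{2^{-n}}{c_n}\leq22\qquad(i\in\Z).$$
\end{lemma}
\begin{proof}
Since $g\geq k$, we have $2^{-n-1}/c_n\leq1$. At most one $n\in\Lambda$ has $s_{n+1}=\infty$, and for the others $2^{-n-1}/c_n\leq k(s_{n+1})/g(s_{n+1})$. It is therefore enough to prove
$$\sum_{l\in G}\frac{k(s_l)}{g(s_l)}\leq10$$
for any finite interval of integers $G$ with $s_l\in\overline{J_i}\cap(0,\infty)$ for all $l\in G$. We distinguish the two cases in \eqref{eqn:dichotomy}.

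Suppose that $A$ varies by a factor at most $2$, and let $t=s_{\min G}$. Then
$$\frac{k(s_l)}{g(s_l)}\leq\frac{2A(t)s_l^{-1/p}}{g(s_l)}\leq\frac{4A(t)}{p}\int_{s_l}^{2^ps_l}\frac{s^{-1/p}}{g(s)}\frac{ds}{s}.$$
The intervals of integration are disjoint, so the sum is at most $4k(t)Hg(t)\leq4$.

Suppose that $B$ varies by a factor at most $2$, and let $t=s_{\max G}$. If $l,l+2\in G$, then $B(s_{l+2})\geq B(s_l)/2$, which means that $s_{l+2}^{1/q}\geq2s_l^{1/q}$. This forces $q<\infty$, and
$$\frac{k(s_l)}{g(s_l)}\leq\frac{2B(t)s_l^{-1/q}}{g(s_l)}\leq\frac{4B(t)}{q}\int_{s_l}^{s_{l+2}}\frac{s^{-1/q}}{g(s)}\frac{ds}{s}.$$
These intervals cover each point of $(0,t)$ at most twice, so the corresponding terms add up to at most $8k(t)Hg(t)\leq8$. There remain at most two terms, each bounded by $1$.
\end{proof}

\begin{theorem}\label{thm:majorant}
Let $T$ be a subconvex family of weak types $(X_0,p)$ and $(X_1,q)$ with constant $1$, and let $x\in\cD$. For every decreasing function $g$ with $[\mu(x),g]\leq1$ there is an $a\in S(\si)_+$ such that
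$$\mu(a)\leq g\qquad\text{and}\qquad T_\al x\leq Ca\quad\text{for all }\al .$$
The constant $C$ depends only on $p$ and $C_0$. The operators $a$ may be taken in one commutative algebra, independent of $g$.
\end{theorem}
\begin{proof}
We may assume that $x\neq0$. Let $\Delta_n=e_n-e_{n+1}$ for $n\in\Lambda$, with $e_{n+1}=0$ if $n=\max\Lambda$, and define
$$a=\sum_{n\in\Lambda}c_n\Delta_n.$$
The $c_n$ decrease, so $\|ae_n\|_\infty\leq c_n$. As $\si(e_n^\perp)\leq s_n$, the operator $a$ is measurable and $\mu_s(a)\leq c_n\leq g(s)$ for $s\in I_n$.

Fix $\al$ and $l\in\Lambda$, and let $\xi$ be a vector in the range of $e_l$. The operators $Z_{j,\al}^{1/2}e_l$ are bounded. If $\Lambda$ has no largest element, they vanish on $\bigwedge_ne_n$ by \eqref{eqn:chain}. Put $u_i^2=\sum_{i(n)=i}c_n\|\Delta_n\xi\|^2$. By \eqref{eqn:chain}, the Cauchy--Schwarz inequality and Lemma~\ref{lem:block},
$$\|Z_{j,\al}^{1/2}\xi\|\lesssim\sum_i2^{-|j-i|/4}\sum_{n:\,i(n)=i}2^{-n/2}\|\Delta_n\xi\|\lesssim\sum_i2^{-|j-i|/4}u_i .$$
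Convolution with $(2^{-|i|/4})_i$ is bounded on $l^2(\Z)$, and therefore
$$\sum_j\|Z_{j,\al}^{1/2}\xi\|^2\lesssim\sum_iu_i^2=\langle a\xi,\xi\rangle .$$
In other words, $Y_N=\sum_{-N\leq j<N}Z_{j,\al}$ satisfies $e_lY_Ne_l\leq Cae_l\leq Ca$. Since $\inf_{l\in\Lambda}s_l=0$, we may pass to the limit in measure and get $Y_N\leq Ca$. Letting $N\to\infty$ in \eqref{eqn:sumZ} completes the proof.
\end{proof}

\section{Characterization of majorants}
\label{sec:char}

From here until the appendix, $X_0=L^p$ and $X_1=L^q$. We show that the condition in Theorem~\ref{thm:majorant} cannot be weakened. The first lemma extracts information from a majorant by averaging. In it, $\cR$ is a von Neumann algebra with a normal, semi-finite, faithful trace $\nu$, and $\cN=L^\infty(\R_+)\vNT\cR$ carries the product trace $\si$. We read $0/0$ as $0$.

\begin{lemma}\label{lem:test}
Let $e\in\cR$ be a projection with $0<\nu(e)<\infty$, let $z_1,\ldots,z_m\in\cR e$, and put
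$$b=\frac{1}{m\,\nu(e)}\sum_{i=1}^mz_iz_i^*.$$
Suppose that $f\geq0$ and $a\in S(\si)_+$ satisfy $f\ot z_iz_i^*\leq a$ for all $i$. Then
$$\int_0^\infty\frac{\mu_s(wf\ot b)}{\mu_s(a)}\,ds\leq\int_0^\infty w\qquad(w\in L^1(\R_+)_+).$$
\end{lemma}
\begin{proof}
By monotone convergence we may assume that $f$ and $w$ are bounded. Let $\eps>0$ and $y=f^{1/2}\ot z_i$. From $yy^*\leq a+\eps$ and $y=y(1\ot e)$ we get
$$y^*(a+\eps)^{-1}y\leq1\ot e.$$
Multiply by the central element $w\ot1$, take traces and average over $i$. With $W=wf\ot b\in L^1(\cN)$, this gives $\si((a+\eps)^{-1}W)\leq\int w$. The function $\psi(v)=\eps^{-1}-(v+\eps)^{-1}$ is continuous and increasing, and $\psi(0)=0$. Hence
$$\si((a+\eps)^{-1}W)=\eps^{-1}\si(W)-\si(\psi(a)W)\geq\int_0^\infty\big(\eps^{-1}-\psi(\mu_s(a))\big)\mu_s(W)\,ds .$$
The last integrand equals $\mu_s(W)/(\mu_s(a)+\eps)$. Now let $\eps\downarrow0$.
\end{proof}

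The second lemma concerns functions only.

\begin{lemma}\label{lem:weight}
Let $0\neq f\in L^p+L^q$ and $g$ be decreasing functions such that
$$\int_0^\infty\frac{\mu_s(wf\ot|\theta'|)}{g(s)}\,ds\leq K\int_0^\infty w\qquad(w\in L^1(\R_+)_+).$$
Then $[f,g]\lesssim_{p,q}K$.
\end{lemma}
\begin{proof}
Fix $t>0$ and $0<v<\mu_t(\Theta f)$. The function $w_0(u)=d(v;f(u)\theta)$ is finite, and $\int w_0=d(v;\Theta f)>t$. Choose $\Omega\subset\{w_0>0\}$ with $\int_\Omega w_0=t$, and put $w=w_0\chi_\Omega$. For $u\in\Omega$ we have $f(u)\theta(w(u))=v$. We claim that
\begin{equation}\label{eqn:rescale}
w(u)f(u)\,|\theta'(w(u)s)|\geq cv\,|\theta'(s)|\qquad(u\in\Omega,\ \text{a.e. }s>0),
\end{equation}
with $c=p/q$ if $q<\infty$ and $c=1$ if $q=\infty$. For $q<\infty$ this follows from
$$\theta(s)/q\leq s|\theta'(s)|\leq\theta(s)/p,\qquad\theta(ws)\geq\theta(w)\theta(s).$$
For $q=\infty$ we have $w(u)>1$, so equality holds for $s>1$, while the right side vanishes for $s<1$.

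A change of variables in \eqref{eqn:rescale} gives
$$d(\lambda;wf\ot|\theta'|)\geq\int_\Omega w(u)\,d(\lambda;cv\theta')\,du=t\,d(\lambda;cv\theta')\qquad(\lambda>0).$$
Since $s^{1+1/p}|\theta'(s)|$ is increasing, $|\theta'|\geq3^{-1-1/p}|\theta'(s)|$ on $(s,3s)$. Hence $\mu_s(\theta')\geq3^{-1-1/p}|\theta'(s)|$, and
$$\mu_s(wf\ot|\theta'|)\geq cv\,\mu_{s/t}(\theta')\gtrsim_{p,q}v\,|\theta'(s/t)|.$$
The hypothesis now yields $vt\,Hg(t)\lesssim_{p,q}Kt$. Let $v\uparrow\mu_t(\Theta f)$ and use Lemma~\ref{lem:kTheta}.
\end{proof}

We can now describe a family which plays the part of $\Theta$ for maximal operators. Related families of positive operators were used for counterexamples in \cite{CaR}. Let $\cR$ be a II$_\infty$ factor. Fix mutually orthogonal projections $Q_n\in\cR$ with $\nu(Q_n)=2^n$, $n\in\Z$, and let $e_n=1-\sum_{l<n}Q_l$, so that $\nu(e_n^\perp)=2^n$. Define
$$\cB=\{b\in\cR_+ : \|e_nbe_n\|_\infty\leq\theta(2^n)\text{ for all }n\},\qquad U_bf=f\ot b\quad(b\in\cB).$$
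Since $\mu_t(b)\leq\theta(t/2)$, the $U_b$ are positive linear maps from $L^p+L^q$ to $S(\si)$.

\begin{proposition}\label{pro:U}
The family $U=(U_b)_{b\in\cB}$ has Marcinkiewicz weak types $(p,p)$ and $(q,q)$ with constant $2^{1/p}$. If $0\neq f\in L^p+L^q$ is decreasing, then every majorant $a$ of $Uf$ satisfies $[f,\mu(a)]\lesssim_{p,q}1$.
\end{proposition}
\begin{proof}
Let $r\in\{p,q\}$ be finite, $f\in L^r_+$ and $\lambda>0$. Where $f(u)>0$, put $e(u)=e_{n}$ for the least $n$ with $f(u)2^{-n/r}\leq\lambda$. Elsewhere put $e(u)=1$. Then $e(U_bf)e\leq\lambda$ for all $b\in\cB$, and $\si(e^\perp)\leq2\lambda^{-r}\|f\|_{L^r}^r$. If $q=\infty$, then $\|b\|_\infty\leq1$ for all $b\in\cB$. This proves the first assertion.

For the second, fix $N\geq1$ and a projection $e\in\cR$ with $\nu(e)=2^{-N}$. For $|n|\leq N$, choose partial isometries $v_{n,i}$, $1\leq i\leq2^{n+N}$, with $v_{n,i}^*v_{n,i}=e$ and $\sum_iv_{n,i}v_{n,i}^*=Q_n$. Let $\beta_n=\theta(2^n)-\theta(2^{n+1})$ and consider all operators
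$$z=\sum_{|n|\leq N}\eps_n\beta_n^{1/2}v_{n,i_n}\qquad(\eps_n=\pm1,\ 1\leq i_n\leq2^{n+N}).$$
We have $\|z^*e_lz\|_\infty\leq\sum_{n\geq l}\beta_n=\theta(2^l)$, so $zz^*\in\cB$. The average of $zz^*/\nu(e)$ over all choices is $b=\sum_{|n|\leq N}2^{-n}\beta_nQ_n$. Here $2^{-n}\beta_n$ is the mean of $|\theta'|$ on $(2^n,2^{n+1})$, which dominates $2^{-1-1/p}|\theta'|$ on that interval. Thus
$$\mu(wf\ot b)\geq2^{-1-1/p}\mu\big(wf\ot|\theta'|\chi_{(2^{-N},2^{N+1})}\big).$$
Apply Lemma~\ref{lem:test}, let $N\to\infty$, and conclude by Lemma~\ref{lem:weight}.
\end{proof}

Our main result follows at once.

\begin{theorem}\label{thm:main}
Let $0<p<q\leq\infty$, and let $f,g$ be decreasing functions with $0\neq f\in L^p+L^q$. The following are equivalent.
\begin{enumerate}
\item There is a constant $C$ such that, for all $\cM$ and $\cN$, every subconvex family $T$ of Marcinkiewicz weak types $(p,p)$ and $(q,q)$ with constant $1$, and every $x\geq0$ with $\mu(x)\leq f$, the family $Tx$ has a majorant $a$ with $\mu(a)\leq Cg$.
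\item For some constant $C$, the family $Uf$ has a majorant $a$ with $\mu(a)\leq Cg$.
\item $[f,g]<\infty$.
\end{enumerate}
The best constants in (a) and (b) are comparable to $[f,g]$, up to factors depending only on $p$ and $q$.
\end{theorem}
\begin{proof}
Theorem~\ref{thm:majorant}, applied to the function $[f,g]\,g$, shows that (c) implies (a). Applying (a) to $2^{-1/p}U$ gives (b). If (b) holds, then $[f,g]\leq C[f,\mu(a)]\lesssim_{p,q}C$ by Proposition~\ref{pro:U}.
\end{proof}

\begin{remark}
In general there is no smallest admissible $g$, so the criterion cannot be put in the form \eqref{eqn:scalar}. For example, let $p=1$, $q=\infty$ and $f=\chi_{(0,1)}$. Then $[f,g]<\infty$ means that $G(t)=\int_t^\infty s^{-2}g(s)^{-1}ds$ is finite. If $g$ has this property, then so does $g\sqrt G$, which is $o(g)$ at infinity.
\end{remark}

\section{Boyd interpolation theorems for maximal operators}

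For a symmetric space $F$ and a decreasing function $f\in L^p+L^q$, let
$$N_F(f)=\inf\{\|g\|_F : g\text{ decreasing},\ [f,g]\leq1\}.$$
Theorem~\ref{thm:majorant} and Proposition~\ref{pro:U} show that $U$ is extremal in every symmetric quasi-norm.

\begin{theorem}\label{thm:pairs}
If $T$ is a subconvex family of Marcinkiewicz weak types $(p,p)$ and $(q,q)$ with constant $C_T$, then for any symmetric space $F$ and any $x\in\cD$,
$$\|Tx\|_{F(\cN;l^\infty)}\lesssim_pC_T\,N_F(\mu(x))\lesssim_{p,q}C_T\,\|U\mu(x)\|_{F(L^\infty\vNT\cR;l^\infty)} .$$
Consequently, for a symmetric space $E\subset L^p+L^q$, all such families are bounded from $E(\cM)_+$ to $F(\cN;l^\infty)$ if and only if $N_F(f)\leq C\|f\|_E$ for some $C$ and all decreasing $f\in E$.
\end{theorem}

For $E=F$ the criterion reduces to the condition on the Boyd indices.

\begin{theorem}\label{thm:Boyd}
Let $0<p<q\leq\infty$ and let $E$ be a symmetric quasi-Banach function space on $\R_+$. The following are equivalent.
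\begin{enumerate}
\item $p<p_E$, and $q_E<q$ or $q=\infty$.
\item $E\subset L^p+L^q$, and every subconvex family $T$ of Marcinkiewicz weak types $(p,p)$ and $(q,q)$ satisfies
$$\|Tx\|_{E(\cN;l^\infty)}\lesssim_{p,q,E}C_T\|x\|_E\qquad(x\in E(\cM)_+).$$
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (a). Choose $p<p_1<p_E$ and $q_E<q_1<q$, or $q_1=\infty$ if $q=\infty$. Let $f\in E$ be decreasing. Since $\theta\leq\theta_{p_1,q_1}$, Lemma~\ref{lem:Theta} shows that $f$ belongs to $L^{p_1}+L^{q_1}$ and to $L^p+L^q$. Let $g$ be the function $k_f$ formed with the exponents $p_1,q_1$. By Lemma~\ref{lem:kTheta},
$$k_f\leq2^{1+1/p}g,\qquad\|g\|_E\leq2\|\Theta_{p_1,q_1}f\|_E.$$
By \eqref{eqn:quasiconc} for these exponents,
$$g(t)Hg(t)\leq\int_0^\infty\frac{|\theta'(s)|}{\theta_{p_1,q_1}(s)}\,ds=\frac{p_1}{p_1-p}+\frac{q_1}{q-q_1},$$
where the last term is absent if $q=\infty$. Hence
\begin{equation}\label{eqn:NE}
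N_E(f)\lesssim_p\Big(\frac{p_1}{p_1-p}+\frac{q_1}{q-q_1}\Big)\|\Theta_{p_1,q_1}f\|_E,
\end{equation}
and (b) follows from Lemma~\ref{lem:Theta} and Theorem~\ref{thm:pairs}.

Assume (b). Since $\|k_f\|_E\leq N_E(f)$, Theorem~\ref{thm:pairs} shows that $\Theta$ is bounded on $E$, say with norm $K$. That this forces (a) is essentially known \cite{Mon96}, and the argument is short. We have $\|f\ot\theta\ot\theta\|_E\leq K^2\|f\|_E$, and therefore
$$\|D_{1/s}\|\leq K^2/v\qquad\text{whenever }0<s\leq d(v;\theta\ot\theta).$$
By \eqref{eqn:distTheta} we may take $s=v^{-p}\log v^{-p}$ for $v<1$. For small $v$ this gives an $s>1$ with $\|D_{1/s}\|<s^{1/p}$, and submultiplicativity yields $p<p_E$. If $q<\infty$, we may take $s=v^{-q}\log v^q$ for $v>1$. For large $v$ this gives an $s<1$ with $\|D_{1/s}\|<s^{1/q}$, and so $q_E<q$.
\end{proof}

For a family consisting of one midpoint subconvex map, this is \cite{Dir}, Theorem 4.8, with another constant and without the convexity assumption on $E$. We next determine the order of the constant in $L^r$. For projections $x$, an upper bound with the exponent $1+1/r$ was noted in \cite{GPP}.

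\begin{corollary}\label{cor:constant}
Let $0<p<r<q\leq\infty$. Let $K_r$ be the least constant such that $\|Tx\|_{L^r(\cN;l^\infty)}\leq K_rC_T\|x\|_{L^r}$ for all subconvex families of Marcinkiewicz weak types $(p,p)$ and $(q,q)$ and all $x\geq0$. Then
$$K_r\simeq_{p,q}\kappa^{1+\frac1r},\qquad\kappa=\frac r{r-p}+\frac q{q-r},$$
where $q/(q-r)=1$ if $q=\infty$. The lower bound already holds for positive linear maps.
\end{corollary}
\begin{proof}
Take $p_1=(p+r)/2$ and $q_1=(r+q)/2$ in \eqref{eqn:NE}. The bracket there is at most $2\kappa$, and
$$\|\theta_{p_1,q_1}\|_{L^r}^r=\frac{p_1}{r-p_1}+\frac{q_1}{q_1-r}\leq2\kappa .$$
This proves the upper bound. Now let $a$ be a majorant of $U\chi_{(0,1)}$. Proposition~\ref{pro:U}, at $t=1$, gives $\int|\theta'|/\mu(a)\lesssim_{p,q}1$. By H\"older's inequality,
$$\kappa\simeq_{p,q}\int_0^\infty|\theta'|^{\frac r{r+1}}\leq\Big(\int_0^\infty\frac{|\theta'|}{\mu(a)}\Big)^{\frac r{r+1}}\|a\|_{L^r}^{\frac r{r+1}},$$
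which is the lower bound.
\end{proof}

\section{Doob's maximal inequality}

From now on $p=1$ and $q=\infty$. Then $k_f(t)=t^{-1}\int_0^tf$ for decreasing $f$, so that $[f,g]$ is given by \eqref{eqn:Muck}. A \emph{filtration} is an increasing sequence of von Neumann subalgebras on which the trace is semi-finite, and $\cE_n$ denotes the associated trace preserving conditional expectations. Cuculescu's inequality (\cite{Cuc71}, and \cite{Ran02} for the semi-finite case) states that for $x\in L^1(\cM)_+$ and $\lambda>0$ there is a projection $e$ with
$$e\cE_n(x)e\leq\lambda\quad(n\geq1),\qquad\tau(e^\perp)\leq\|x\|_{L^1}/\lambda .$$
Thus $(\cE_n)$ has weak types $(1,1)$ and $(\infty,\infty)$ with constant $1$.

For lower bounds we use a matrix filtration of the kind employed by Junge and Xu \cite{JuX05}. Let $(\delta_k)$ be the standard basis of $\mathbb C^N$, and for $1\leq n\leq N$ put
$$\mathcal A_n=M_n\oplus l^\infty_{N-n}\subset M_N,\qquad\xi_n=N^{-1/2}(\delta_1+\dots+\delta_n).$$

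\begin{lemma}\label{lem:Volterra}
The conditional expectation of the rank one projection $\xi_N\xi_N^*$ onto $\mathcal A_n$ dominates $\xi_n\xi_n^*$. For $1\leq k\leq N$, the $k$-th largest eigenvalue of $b_N=N^{-1}\sum_{n=1}^N\xi_n\xi_n^*$ is at least $(\pi k)^{-2}$.
\end{lemma}
\begin{proof}
The conditional expectation is the sum of $\xi_n\xi_n^*$ and a positive diagonal matrix. The entries of $N^2b_N$ are $N+1-\max\{k,l\}$. Its inverse is the tridiagonal matrix with diagonal $(1,2,\ldots,2)$ and off-diagonal entries $-1$. The eigenvalues of the latter are $4\sin^2\frac{(2k-1)\pi}{4N+2}\leq\pi^2k^2/N^2$.
\end{proof}

\begin{theorem}\label{thm:Doob}
Let $f,g$ be decreasing functions with $0\neq f\in L^1+L^\infty$.
\begin{enumerate}
\item If $[f,g]<\infty$, then for every filtration and every $x\geq0$ with $\mu(x)\leq f$, the martingale $(\cE_nx)$ has a majorant $a$ with $\mu(a)\lesssim[f,g]\,g$.
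\item Consider the filtration $L^\infty(\R_+)\vNT(M_n\oplus l^\infty)$ of $L^\infty(\R_+)\vNT B(l^2)$. If $(\cE_nx)$ has a majorant with $\mu(a)\leq g$ whenever $x\geq0$ and $\mu(x)\leq f$, then $[f,g]\lesssim1$.
\item Let $E\subset L^1+L^\infty$ and $F$ be symmetric spaces, and suppose that $F$ has the Fatou property. The inequality
$$\|(\cE_nx)\|_{F(\cM;l^\infty)}\leq C\|x\|_E\qquad(x\in E(\cM)_+)$$
holds for all filtrations, with some $C$, if and only if $N_F(f)\leq C'\|f\|_E$ for some $C'$ and all decreasing $f\in E$.
\end{enumerate}
\end{theorem}
\begin{proof}
Part (a) and the sufficiency in (c) follow from Theorem~\ref{thm:majorant}. For the converses, let $x_N=f\ot\xi_N\xi_N^*$, where $M_N$ is viewed as a corner of $B(l^2)$. Then $\mu(x_N)=f$ almost everywhere. Any majorant $a_N$ of $(\cE_nx_N)$ dominates $f\ot z_nz_n^*$, where $z_n=\xi_n\delta_1^*$ and $n\leq N$. Since $|\theta'(s)|=s^{-2}\chi_{(1,\infty)}(s)$, Lemmas~\ref{lem:test} and \ref{lem:Volterra} give
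\begin{equation}\label{eqn:DoobTest}
\int_0^\infty\frac{\mu_s(wf\ot|\theta'|\chi_{(1,N)})}{\mu_s(a_N)}\,ds\leq\pi^2\int_0^\infty w\qquad(w\in L^1(\R_+)_+).
\end{equation}
For (b), take $\mu(a_N)\leq g$, let $N\to\infty$ and apply Lemma~\ref{lem:weight}.

For (c), take $\|a_N\|_F\leq2C\|f\|_E$. The numbers $\mu_t(a_N)$ are then bounded for each $t>0$. By Helly's theorem, a subsequence of $\mu(a_N)$ converges pointwise to a decreasing function $g$, and the Fatou property gives $\|g\|_F\leq2C\|f\|_E$. Fatou's lemma in \eqref{eqn:DoobTest} and Lemma~\ref{lem:weight} show that $[f,g]\lesssim1$.
\end{proof}

\begin{remark}
By Muckenhoupt's theorem \cite{Muc72}, condition \eqref{eqn:Muck} holds precisely when $u\mapsto\int_t^\infty u(s)\,ds/s$ is bounded from $L^2(g\,dt)$ to $L^2(f\,dt)$. The same Hardy operator appears in the dual Doob inequality of \cite{JSWZ}. For Banach spaces in duality, norm estimates for majorants can also be derived from that inequality.
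\end{remark}

The following choice of $g$ is convenient near $L^1$. For $\beta\geq0$, let $\Phi_\beta(t)=t(1+\log^+t)^\beta$.

\begin{corollary}\label{cor:LlogL}
If $x\geq0$ and $\tau(\Phi_1(x))<\infty$, then $(\cE_nx)$ has a majorant $a$ with
$$\mu_t(a)\lesssim1+\frac1t\int_0^t\Phi_1(\mu_s(x))\,ds\qquad(t>0).$$
In particular, if the trace is finite, every positive martingale generated by an element of $L\log L$ has a majorant in $L^{1,\infty}$.
\end{corollary}
\begin{proof}
Let $g$ be the right hand side. Fix $t>0$ and put $P=\int_0^t\mu(x)$ and $L=1+\log^+(P/t)$. Jensen's inequality gives $\int_0^t\Phi_1(\mu(x))\geq PL$, so $g(s)\geq\max\{1,PL/s\}$ for $s\geq t$. Therefore
$$P\int_t^\infty\frac{ds}{s^2g(s)}\leq\int_t^{\max\{t,P\}}\frac{ds}{Ls}+P\int_{\max\{t,P\}}^\infty\frac{ds}{s^2}\leq2,$$
and Theorem~\ref{thm:Doob}(a) applies.
\end{proof}

\section{Martingales with several parameters}

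We first prove the endpoint inequality for the strong maximal operator. The filtrations are not required to commute. The case of two filtrations on different factors of a tensor product is the inequality conjectured in \cite{CGP}. The scheme of iterating a bound for majorants and ending with Cuculescu's inequality is classical in the commutative case, and it is also used in \cite{CGP}.

\begin{theorem}\label{thm:strong}
Let $(\cE^1_n),\ldots,(\cE^m_n)$ be the conditional expectations of $m$ filtrations of $\cM$. For every $x\in L^1(\cM)_+$ and $\lambda>0$ there is a projection $e\in\cM$ such that
$$e\,\cE^1_{n_1}\cdots\cE^m_{n_m}(x)\,e\leq\lambda\quad(n_1,\ldots,n_m\geq1),\qquad\tau(e^\perp)\lesssim_m\tau\big(\Phi_{2m-2}(x/\lambda)\big).$$
\end{theorem}
\begin{proof}
We claim that for any filtration, any $\beta\geq0$ and any $y\geq0$ with $\tau(\Phi_{\beta+2}(y))<\infty$, there is a $y'\geq0$ such that
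\begin{equation}\label{eqn:step}
\cE_ny\leq C(1+y')\quad(n\geq1),\qquad\tau(\Phi_\beta(y'))\lesssim_\beta\tau(\Phi_{\beta+2}(y)),
\end{equation}
with $C$ absolute. Let $h=\Phi_1(\mu(y))$ and $\bar h(t)=t^{-1}\int_0^th$. By Corollary~\ref{cor:LlogL} there is an $a$ with $\mu(a)\leq1+\bar h$ such that a fixed multiple of $a$ dominates all $\cE_ny$. Put $y'=(a-3)_+$. The first part of \eqref{eqn:step} is then clear, and $d(v;y')\leq d(v+2;\bar h)$. If $\bar h(t)>2u$, then $\int_{\{h>u\}}h>tu$. Hence $d(2u;\bar h)\leq u^{-1}\int_{\{h>u\}}h$, and
\begin{align*}
\tau(\Phi_\beta(y'))&\leq\int_0^\infty\Phi_\beta'(v)\,d(v+2;\bar h)\,dv\lesssim_\beta\int_1^\infty\frac{(1+\log u)^\beta}{u}\Big(\int_{\{h>u\}}h\Big)du\\
&\leq\int_0^\infty\Phi_{\beta+1}(h)\lesssim_\beta\tau(\Phi_{\beta+2}(y)).
\end{align*}
In the last step we used $\log^+\Phi_1(t)\leq2\log^+t$. This proves the claim.

We may assume that $\tau(\Phi_{2m-2}(x))<\infty$. Apply the claim $m-1$ times, starting with the last filtration. As conditional expectations are positive and unital, we find a constant $K_m$ and a $y\geq0$ with
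$$\cE^2_{n_2}\cdots\cE^m_{n_m}x\leq K_m(1+y),\qquad\tau(y)\lesssim_m\tau(\Phi_{2m-2}(x)).$$
Cuculescu's inequality for $(\cE^1_ny)$ at level $1$ proves the theorem for $\lambda=2K_m$. The general case follows by applying this to $2K_mx/\lambda$.
\end{proof}

Our last result is a noncommutative version of a theorem of Saks \cite{Sak35}. As in the classical arguments, a small exceptional set is spread out by taking independent copies. Tensor copies serve a similar purpose in \cite{HLRW}, Section 3.

\begin{theorem}\label{thm:Saks}
Let $m\geq2$, and let $\Psi:[0,\infty)\to[0,\infty)$ be increasing, with $\Psi(0)=0$ and
$$\liminf_{t\to\infty}\Psi(t)/\Phi_{2m-2}(t)=0.$$
There are a filtration of the hyperfinite II$_1$ factor $\cR_0$, with weak$^*$ dense union, and an $x\in L^1(\cR_0^{\vNT m})_+$ with $\tau(\Psi(x))<\infty$, such that
$$\limsup_{n_1,\ldots,n_m\to\infty}\|e\,(\cE_{n_1}\ot\dots\ot\cE_{n_m})(x)\,e\|_\infty=\infty$$
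for every nonzero projection $e\in\cR_0^{\vNT m}$.
\end{theorem}
\begin{proof}
Implied constants depend only on $m$. After adding $t$ to $\Psi$, we may assume that $\Psi(t)\geq t$. Let $R(N)$ be the number of $m$-tuples of positive integers with product at most $N$. Summing over $k_1,\ldots,k_{m-1}\leq N^{1/(m-1)}$ shows that $R(N)\gtrsim N(\log N)^{m-1}$. By Lemma~\ref{lem:Volterra}, there is a projection $Q\in M_N^{\ot m}$ of rank $R(N)$ with
\begin{equation}\label{eqn:hyperbola}
b_N^{\ot m}\geq\pi^{-2m}N^{-2}Q .
\end{equation}
For $j\geq1$, choose $c_j$ with $\log c_j\geq j$ and $\Psi(c_j)\leq j^{-2}2^{-j}c_j(\log c_j)^{2m-2}$. Put
$$N_j=\lceil c_j(\log c_j)^{m-1}/j\rceil,\qquad R_j=R(N_j),\qquad\rho_j=R_j/N_j^m,\qquad K_j=\lceil j/\rho_j\rceil .$$
Then $N_j\geq c_j$, so $R_j\gtrsim N_j(\log c_j)^{m-1}$. It follows that
\begin{equation}\label{eqn:param}
\frac{c_jR_j}{N_j^2}\gtrsim j,\qquad\frac{K_j\Psi(c_j)}{N_j^m}\leq\frac{2j\Psi(c_j)}{R_j}\lesssim2^{-j}.
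\end{equation}

Let $\cR_0$ be the infinite tensor product, with respect to the normalized traces, of $K_1$ copies of $M_{N_1}$, followed by $K_2$ copies of $M_{N_2}$, and so on. Number the factors by $l\geq1$, and write $j(l)=j$ for those in the $j$-th group. The filtration consists of the algebras generated by the first $l-1$ factors and the subalgebra $\mathcal A_n$ of the $l$-th factor, with the pairs $(l,n)$ in lexicographic order.

The algebra $\cR_0^{\vNT m}$ is the tensor product over $l$ of the algebras $M_N^{\ot m}$, $N=N_{j(l)}$. In its $l$-th factor, let $P_l=(\xi_N\xi_N^*)^{\ot m}$, and let $Q_l$ be the projection from \eqref{eqn:hyperbola}. The $P_l$ commute. By \eqref{eqn:param}, $\sum_l\Psi(c_{j(l)})\tau(P_l)<\infty$. Hence $x=\sup_lc_{j(l)}P_l$ is well defined, and $\tau(x)\leq\tau(\Psi(x))<\infty$.

Suppose that for some projection $e$ the upper limit in the theorem is less than $\lambda<\infty$. Let $j$ be large, and let $j(l)=j$. For $1\leq n_1,\ldots,n_m\leq N_j$, consider
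$$z=c_j^{1/2}\,\xi_{n_1}\delta_1^*\ot\dots\ot\xi_{n_m}\delta_1^*$$
in the $l$-th factor. By Lemma~\ref{lem:Volterra}, $zz^*$ is dominated by the term of the martingale with indices $(l,n_1),\ldots,(l,n_m)$. Thus $\|z^*ez\|_\infty=\|ezz^*e\|_\infty\leq\lambda$. The right support of $z$ has trace $N_j^{-m}$, so $\tau(ezz^*)\leq\lambda N_j^{-m}$. Averaging over $n_1,\ldots,n_m$ and using \eqref{eqn:hyperbola} and \eqref{eqn:param}, we obtain
$$\tau(eQ_l)\lesssim\frac{\lambda N_j^2}{c_jN_j^m}=\lambda\rho_j\frac{N_j^2}{c_jR_j}\lesssim\frac{\lambda\rho_j}{j}.$$
The $K_j$ projections $Q_l$ with $j(l)=j$ are independent and have trace $\rho_j$. Therefore $Y=(K_j\rho_j)^{-1}\sum_{j(l)=j}Q_l$ satisfies $\|Y-1\|_{L^2}^2\leq(K_j\rho_j)^{-1}\leq1/j$, and
$$\tau(e)\leq\tau(eY)+\|Y-1\|_{L^2}\lesssim\lambda/j+j^{-1/2}.$$
Letting $j\to\infty$ shows that $e=0$.
\end{proof}

\begin{remark}
The martingale in Theorem~\ref{thm:Saks} does not converge bilaterally almost uniformly, since convergence would make the upper limit finite for some $e\neq0$. For $m=2$, convergence holds in $L\log^2L$ by \cite{CGP}, Theorem A, so this is the largest Orlicz class with that property. Theorem~\ref{thm:Saks} also shows that in Theorem~\ref{thm:strong} one cannot replace $\Phi_{2m-2}$ by a Young function $\Psi$ as above. For $m=2$ and $\Psi=o(\Phi_2)$, the latter fact is the main result of \cite{GPP}.
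\end{remark}

\appendix

\section{Other endpoint spaces}

Theorem~\ref{thm:majorant} was proved for arbitrary symmetric spaces $X_0,X_1$. We show here that it is optimal whenever both are Banach spaces. The quantities $k_f$ and $[f,g]$ now refer to $X_0,X_1$ and to arbitrary exponents $0<p<q\leq\infty$.

\begin{theorem}\label{thm:Banach}
Let $X_0,X_1$ be symmetric Banach function spaces. There is a family $V$ of positive linear maps from $X_0+X_1$ to $\cR$, of weak types $(X_0,p)$ and $(X_1,q)$ with constant $2^{1/p}$, with the following property. If $f\neq0$ is decreasing, then every majorant $a$ of $Vf$ satisfies $[f,\mu(a)]\lesssim_{p,q}1$.
\end{theorem}
\begin{proof}
We use the notation of Proposition~\ref{pro:U}. For $l\in\Z$, let $\cB_l$ be the set of $b\in\cR_+$ with $\|e_nbe_n\|_\infty\leq\theta(2^{n-l})$ for all $n$. Let $V$ consist of all maps $h\mapsto\phi(h)b$, where $l\in\Z$, $b\in\cB_l$, and $\phi$ is a positive functional with $\phi(h)\leq k_h(2^l)$ for all $h\geq0$. By \eqref{eqn:quasiconc},
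$$\|e_n\phi(h)be_n\|_\infty\leq k_h(2^l)\theta(2^{n-l})\leq k_h(2^n).$$
Hence $\mu_t^+(Vh)\leq2^{1/p}k_h(t)$, which gives the weak type estimates.

The map $h\mapsto k_h(2^l)$ is a lattice norm. By the Hahn--Banach theorem, one of the functionals above satisfies $\phi(f)=k_f(2^l)$. Thus $a\geq k_f(2^l)b$ for all $b\in\cB_l$. Apply Proposition~\ref{pro:U} with the trace $2^{-l}\nu$, the projections $Q_{n+l}$, the function $\chi_{(0,1)}$ and the majorant $\chi_{(0,1)}\ot a/k_f(2^l)$. At $t=1$ it gives
$$k_f(2^l)\,H\mu(a)(2^l)\lesssim_{p,q}1 .$$
Finally, for $2^{l-1}\leq t\leq2^l$ we have $k_f(t)\leq2^{1/p}k_f(2^l)$ and $H\mu(a)(t)\leq H\mu(a)(2^l)$.
\end{proof}

For example, let $1\leq p<q<\infty$, $X_0=L^{p,1}$ and $X_1=L^{q,1}$. By Holmstedt's formula \cite{Hol70}, $k_f$ is then equivalent, for decreasing $f$, to Calder\'on's operator
$$S_{p,q}f(t)=t^{-1/p}\int_0^ts^{1/p}f(s)\frac{ds}{s}+t^{-1/q}\int_t^\infty s^{1/q}f(s)\frac{ds}{s}.$$
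Theorems~\ref{thm:majorant} and \ref{thm:Banach} thus give the maximal analogue of Calder\'on's characterization. Majorants with $\mu(a)\lesssim g$ exist for all subconvex families of these weak types, and all $x\geq0$ with $\mu(x)\leq f$, if and only if
$$\sup_{t>0}S_{p,q}f(t)\,Hg(t)<\infty .$$

\end{document}
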